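# Wasserstein barycenters beyond the exponent 1/4: sharp stability and sampling rates

Claude

*Autonomous unpublished manuscript*

**Abstract.** Carlier, Guérin and Mérigot proved that $W_2(\mu_P,\mu_Q)\lesssim\mathcal W_1(P,Q)^{1/4}$ whenever the population $P$ gives positive mass to bounded densities. Under the same hypothesis we prove the stronger bound $W_1(\mu_P,\mu_Q)\lesssim\mathcal W_1(P,Q)^{1/2}$. If $P$ is concentrated on uniformly bounded densities, we find the optimal exponent for every pair of Wasserstein distances; in particular $W_2(\mu_P,\mu_Q)\lesssim\mathcal W_2(P,Q)^{1/3}$. The estimates extend to unbounded and singular measures. They also hold for doubly entropic barycenters, with the same constants and no bias term. Finally, empirical barycenters converge at rate $n^{-1/2}$ in $W_1$ and $n^{-1/4}$ in $W_2$, and both rates are minimax optimal.

## 1. Setting and known results

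Let $B$ be the closed unit ball of $\mathbb R^d$; other radii follow by dilation. Let $\omega_k$ be the volume of the unit ball of $\mathbb R^k$. A *population* is an element of $\mathcal P(\mathcal P(B))$. We write $\mathcal W_p$ for the $p$-Wasserstein distance between populations with ground metric $W_p$.

For $\lambda,\tau\ge0$ put
$$\mathrm{OT}_\lambda(\rho,\mu)=\min_{\pi\in\Pi(\rho,\mu)}\int\tfrac12|x-y|^2\,d\pi+\lambda\,\mathrm{KL}(\pi\,|\,\rho\otimes\mu),$$
$$f_\rho(\mu)=\mathrm{OT}_\lambda(\rho,\mu)+\tau H(\mu),\qquad F_P(\mu)=\int f_\rho(\mu)\,dP(\rho).$$
Here $H(\mu)=\int\mu\log\mu$, and terms with a zero coefficient are omitted. A *barycenter* $\mu_P$ is a minimizer of $F_P$ on $\mathcal P(B)$. We assume throughout that
$$0\le\lambda\le2\tau .$$
This covers classical barycenters ($\lambda=\tau=0$) [AC], entropic ones ($\lambda=0$) [CEK], and Chizat's doubly entropic ones with $\tau=\lambda$ or with the debiased choice $\tau=\lambda/2$ [Ch].

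The best previous stability result is due to Carlier, Guérin and Mérigot [CGM]. They assume
$$P\big(\|\rho\|_\infty\le M\big)\ge\alpha>0\tag{H}$$
and prove, for $\lambda=0$ and every $Q$, that
$$W_2(\mu_P,\mu_Q)\le2^{d+4}(6d^2\omega_dM/\alpha)^{1/4}\,\mathcal W_1(P,Q)^{1/4}.\tag{1}$$
This improved the exponent $1/6$ of [CDM1], and $1/4$ is optimal for this pair of distances. For $\lambda=\tau>0$ they obtain the biased bound $C[\mathcal W_1(P,Q)+\lambda(|\log\lambda|+1)]^{1/4}$.

Their proof uses Mérigot's $1/4$-stability theorem for Brenier maps [M]; see also [CPP]. That theorem has been extended to upper Ahlfors regular sources by Ford [F] and to $L^s$ sources in [WW, R]. For maps, the exponent $1/3$ with respect to $W_2$ is known when the source is fixed and uniform on a convex body [O], with later extensions to log-concave sources [WW2]. These are results on two-marginal transport, and they do not treat population barycenters.

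For empirical barycenters, [CDM1] gives the $W_2$ rate $n^{-1/30}$ under hypotheses stronger than (H). The $W_2$ rate $n^{-1/2}$ of [LPRS] requires the potentials from the barycenter to be smooth and strongly convex.

## 2. New results

For a convex function $\phi:\mathbb R^d\to\mathbb R$ and $r>0$, set $h=rd$ and
$$\Delta_r\phi(x)=\frac1d\sum_{i=1}^d\big[\phi(x+he_i)+\phi(x-he_i)-2\phi(x)\big]\ge0 .$$
For $\theta\in(0,1]$ define
$$\kappa_\theta(\rho)=\sup\Big\{r^{-1-\theta}\int\Delta_r\phi\,d\rho:\ r>0,\ \phi\text{ convex and 1-Lipschitz}\Big\}.$$
This function of $\rho$ is lower semicontinuous, hence Borel. Lemma 5 shows that $\kappa_1(\rho)\le2d^2\omega_{d-1}\|\rho\|_\infty$. It also bounds $\kappa_\theta$ for $L^s$ densities and for some singular measures.

**Theorem 1 (stability).** Suppose that a Borel set $S\subset\mathcal P(B)$ satisfies $P(S)\ge\alpha>0$ and $\int_S\kappa_\theta\,dP\le K\,P(S)$. Let $Q$ be any population, and let $\mu_P,\mu_Q$ be any barycenters.

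(a) We have
$$W_1(\mu_P,\mu_Q)\le19\,K^{\frac1{1+\theta}}\big(\mathcal W_1(P,Q)/\alpha\big)^{\frac\theta{1+\theta}}.$$

(b) If $\alpha=1$, then for every $p\in[1,\infty]$,
$$W_1(\mu_P,\mu_Q)\le19\,K^{\frac p{p+\theta}}\,\mathcal W_p(P,Q)^{\frac{p\theta}{p+\theta}}.$$

Bounds in $W_q$ follow from $W_q^q\le2^{q-1}W_1$. Under (H), part (a) gives
$$W_2(\mu_P,\mu_Q)\le\sqrt{2W_1(\mu_P,\mu_Q)}\le8\,(d^2\omega_{d-1}M/\alpha)^{1/4}\,\mathcal W_1(P,Q)^{1/4}.$$
Thus (a) implies (1) and doubles the exponent that (1) gives in $W_1$. It also removes the factor $2^d$ and the entropic bias term.

If $\int\|\rho\|_\infty\,dP<\infty$, part (b) gives
$$W_2(\mu_P,\mu_Q)\lesssim\mathcal W_2(P,Q)^{1/3},\qquad W_1(\mu_P,\mu_Q)\lesssim\mathcal W_\infty(P,Q).$$
No lower density bound, connectedness or log-concavity is needed, and $Q$ may consist of discrete measures. For example, moving all the measures onto a grid of mesh $\varepsilon$ changes the barycenter by $O(\varepsilon)$ in $W_1$, whereas (1) gives $O(\varepsilon^{1/4})$.

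Below, $M_d$ is a sufficiently large constant depending only on $d$.

**Theorem 2 (sharpness).** Let $d\ge2$, $\lambda=\tau=0$ and $q\in[1,\infty)$.

(a) Let $p\in[1,\infty]$, $s\in(1,\infty]$ and $\theta=1-1/s$. There are $c>0$ and pairs $P_+\ne P_-$, concentrated on $\{\|\rho\|_{L^s}\le M_d\}$, with $\mathcal W_p(P_+,P_-)\to0$ and
$$W_q^q(\mu_{P_+},\mu_{P_-})\ge c\,\mathcal W_p(P_+,P_-)^{\frac{p\theta}{p+\theta}}.$$

(b) Let $\alpha\in[\frac12,1)$. There are $c>0$ and pairs $P_+\neq P_-$ satisfying (H) with constants $M_d,\alpha$, such that $\mathcal W_\infty(P_+,P_-)\to0$ and
$$W_q^q(\mu_{P_+},\mu_{P_-})\ge c\,\mathcal W_\infty(P_+,P_-)^{1/2}.$$

So every exponent in Theorem 1 is optimal over its class of populations, and the condition $\alpha=1$ in Theorem 1(b) cannot be dropped.

**Theorem 3 (sampling).** Suppose $P(\kappa_1\le K)\ge\alpha>0$ with $K\ge1$; such a $K$ exists under (H). Let $\rho_1,\dots,\rho_n$ be independent with law $P$. Let $\hat\mu_n$ be a measurably chosen barycenter of $P_n=\frac1n\sum_i\delta_{\rho_i}$. Then
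$$\big(\mathbb E\,W_1^2(\hat\mu_n,\mu_P)\big)^{1/2}\le\frac{32K}{\alpha\sqrt n}.$$
Hence $\mathbb E\,W_q(\hat\mu_n,\mu_P)\lesssim n^{-1/(2q)}$ for $q\in[1,\infty)$. For $d\ge2$ and $\lambda=\tau=0$, no estimator has a better rate uniformly over the populations satisfying (H) with $M=M_d$ and $\alpha=3/4$.

We also improve the exponent $1/16$ in the Fisher information estimate [CGM, Theorem 3.5].

**Proposition 4.** If $\lambda=0<\tau$ and $P$ satisfies (H), then for every $Q$,
$$\|\nabla\log\mu_P-\nabla\log\mu_Q\|_{L^2(\mu_P)}\le C_{d,M,\alpha}\,\tau^{-1}\,\mathcal W_1(P,Q)^{1/4}.$$

**Method.** As in [CDM1, CGM], we use strong convexity of $F_P$ along linear interpolations. Lemma 5 is a second-difference version of regularity estimates in [CDM2, F, WW]. The case $\lambda=0$ of Lemma 6 is the Fenchel-gap argument of [CPP, M], in the $L^1$ form of [F]. The main new ingredients are the four-point inequality of Lemma 8, the entropic case of Lemma 6, and the examples of Section 7.

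## 3. Preliminaries

### Duality

Write $\mathrm{OT}_\lambda(\rho,\mu)=\frac12\int|x|^2d\rho+\frac12\int|y|^2d\mu-\Gamma(\rho,\mu)$, where
$$\Gamma(\rho,\mu)=\max_{\pi\in\Pi(\rho,\mu)}\int x\cdot y\,d\pi-\lambda\,\mathrm{KL}(\pi\,|\,\rho\otimes\mu).$$
Standard duality [V, N] gives
$$\Gamma(\rho,\mu)=\min_{\psi\in C(B)}\int\phi\,d\rho+\int\psi\,d\mu,\tag{2}$$
where $\phi$ is the convex 1-Lipschitz function on $\mathbb R^d$ defined by
$$\phi(x)=\begin{cases}\max_{y\in B}\,(x\cdot y-\psi(y)),&\lambda=0,\\[2pt] \lambda\log\int e^{(x\cdot y-\psi(y))/\lambda}\,d\mu(y),&\lambda>0.\end{cases}$$
By (2) and symmetry, $\Gamma$ is concave and 1-Lipschitz for $W_1$ in each argument.

Let $(\phi,\psi)$ be optimal in (2), and let $\rho(dx)\pi_x(dy)$ be an optimal plan. For $\rho$-a.e. $x$:

- if $\lambda=0$, then $\pi_x$ is concentrated on $\partial\phi(x)$;
- if $\lambda>0$, then $\pi_x(dy)=e^{(x\cdot y-\phi(x)-\psi(y))/\lambda}\mu(dy)$.

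In both cases the mean of $\pi_x$ lies in $\partial\phi(x)$.

### Second differences

If $\phi$ is convex, $y\in\partial\phi(x)$ and $|z|\le r$, then
$$0\le\phi(x+z)-\phi(x)-y\cdot z\le\Delta_r\phi(x).\tag{3}$$
Indeed, the middle expression $D(z)$ is convex and nonnegative, with $D(0)=0$. The point $z$ is a convex combination of $0$ and the points $\pm he_i$, in which the latter have weights at most $|z_i|/h\le1/d$. Hence $D(z)\le\frac1d\sum_i[D(he_i)+D(-he_i)]=\Delta_r\phi(x)$.

**Lemma 5.** (i) If $s\in(1,\infty]$ and $\theta=1-1/s$, then $\kappa_\theta(\rho)\le2d^{1+\theta}\omega_{d-1}^\theta\|\rho\|_{L^s}$.

(ii) If $\rho(B(x,t))\le Mt^{d-1+\theta}$ for all $x$ and $t>0$, then $\kappa_\theta(\rho)\le C_dM$.

*Proof.* A convex 1-Lipschitz function $g$ on $\mathbb R$ satisfies
$$\int_{\mathbb R}[g(t+h)+g(t-h)-2g(t)]\,dt=h^2g''(\mathbb R)\le2h^2 .$$
Integrating over lines parallel to the axes, we get, for $\phi$ convex and 1-Lipschitz,
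$$\int_{B(0,R)}\Delta_r\phi\,dx\le2\omega_{d-1}R^{d-1}h^2.\tag{4}$$
Also $\Delta_r\phi\le2h$. Thus $\|\Delta_r\phi\|_{L^{1/\theta}(B)}\le2\omega_{d-1}^\theta h^{1+\theta}$, and Hölder's inequality gives (i).

For (ii), let $r\le1$ and $|x'-x|\le r$. Subtract from $\phi$ a supporting affine function at $x'$. Then (3) gives $\Delta_r\phi(x)\le2\Delta_{(d+1)r}\phi(x')$. Average over $x'\in B(x,r)$, integrate in $x$, and use (4):
$$\int\Delta_r\phi\,d\rho\le\frac{2Mr^{\theta-1}}{\omega_d}\int_{B(0,2)}\Delta_{(d+1)r}\phi\,dx'\le C_dMr^{1+\theta}.$$
For $r>1$, use $\Delta_r\phi\le2h$ and $M\ge1$. ∎

## 4. Strong convexity and a four-point inequality

Let $(\phi,\psi,\pi_x)$ be optimal for a pair of measures, as in Section 3. For $\eta\in\mathcal P(B)$ put
$$G_x(\eta)=\begin{cases}\int(\phi(x)+\psi(y)-x\cdot y)\,d\eta(y),&\lambda=0,\\ \lambda\,\mathrm{KL}(\eta\,|\,\pi_x),&\lambda>0.\end{cases}$$

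**Lemma 6.** For $\rho$-a.e. $x$, all $\eta\in\mathcal P(B)$ and all $r>0$,
$$r\,W_1(\eta,\pi_x)\le G_x(\eta)+\Delta_r\phi(x).$$

*Proof for $\lambda=0$.* Let $y\in B$, $\bar y\in\partial\phi(x)$ and $|z|\le r$. By (3),
$$(x+z)\cdot y-\psi(y)\le\phi(x+z)\le\phi(x)+z\cdot\bar y+\Delta_r\phi(x).$$
Optimizing over $z$ gives
$$r|y-\bar y|\le\phi(x)+\psi(y)-x\cdot y+\Delta_r\phi(x).\tag{5}$$
Integrate against $\eta(dy)\pi_x(d\bar y)$.

*Proof for $\lambda>0$.* We use the Laplace transform method of Bobkov and Götze [BG]. Let $Y,Y'$ be independent with law $\pi_x$, let $g$ be 1-Lipschitz, and put $t=r/\lambda$. By Jensen's inequality and symmetry,
$$\mathbb E\,e^{t(g(Y)-\mathbb Eg(Y))}\le\mathbb E\cosh\big(t(g(Y)-g(Y'))\big)\le\mathbb E\cosh(t|Y-Y'|).$$
The function $u\mapsto\log\cosh\sqrt u$ is concave, $\log\cosh$ is convex, and both vanish at $0$. Therefore
$$\cosh(t|z|)\le\prod_i\cosh(tz_i)\le\prod_i\cosh(hz_i/\lambda)^{1/d}.$$
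Moreover $\mathbb E\,e^{z\cdot Y/\lambda}=e^{(\phi(x+z)-\phi(x))/\lambda}$. Hölder's inequality and independence now give
$$\mathbb E\cosh(t|Y-Y'|)\le\prod_i\big(\mathbb E\,e^{hY_i/\lambda}\ \mathbb E\,e^{-hY_i/\lambda}\big)^{1/d}=e^{\Delta_r\phi(x)/\lambda}.$$
By the Donsker–Varadhan inequality,
$$t\int g\,d(\eta-\pi_x)\le\mathrm{KL}(\eta\,|\,\pi_x)+\Delta_r\phi(x)/\lambda .$$
Multiply by $\lambda$ and take the supremum over $g$. ∎

For the rest of this section fix $\rho,\mu,\nu\in\mathcal P(B)$, with $H(\mu)$ and $H(\nu)$ finite if $\tau>0$. Put $\bar\mu=(\mu+\nu)/2$. Fix optimal plans $\pi^\mu,\pi^\nu$ from $\rho$ to $\mu,\nu$, with conditional means $T^\mu(x),T^\nu(x)$. Define
$$m=\int W_1(\pi^\mu_x,\pi^\nu_x)\,d\rho(x).$$
Testing against 1-Lipschitz functions shows that
$$m\ge W_1(\mu,\nu),\qquad m\ge\|T^\mu-T^\nu\|_{L^1(\rho)}.\tag{6}$$
The same quantity $m$ appears in the next two lemmas. This will let strong convexity absorb the effect of all small displacements of $\rho$.

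**Lemma 7 (strong convexity).** The quantity $J(\rho)=f_\rho(\mu)+f_\rho(\nu)-2f_\rho(\bar\mu)$ is nonnegative, and for all $r>0$,
$$J(\rho)\ge\tfrac r2\,m-\kappa_\theta(\rho)\,r^{1+\theta}.$$

*Proof.* Put
$$A=2\Gamma(\rho,\bar\mu)-\Gamma(\rho,\mu)-\Gamma(\rho,\nu),\qquad I=\mathrm{KL}(\mu|\bar\mu)+\mathrm{KL}(\nu|\bar\mu).$$
Both are finite and nonnegative. Since $\tau\ge\lambda/2$,
$$J(\rho)=A+\tau I\ge\tfrac12(A+\lambda I)\ge 0.$$

Let $(\phi,\psi,\pi_x)$ be optimal for $(\rho,\bar\mu)$, with associated $G_x$. Then
$$\int G_x(\pi^\mu_x)\,d\rho=\int\phi\,d\rho+\int\psi\,d\mu-\Gamma(\rho,\mu)+\lambda\,\mathrm{KL}(\mu|\bar\mu).$$
For $\lambda=0$ this is immediate. For $\lambda>0$, integrate against $\pi^\mu$ the identity
$$\log\frac{d\pi^\mu}{d\pi}=\log\frac{d\pi^\mu}{d(\rho\otimes\mu)}+\log\frac{d\mu}{d\bar\mu}(y)+\frac{\phi(x)+\psi(y)-x\cdot y}{\lambda}.$$
Add the corresponding formula for $\nu$. Lemma 6 and the triangle inequality give
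$$A+\lambda I=\int\big[G_x(\pi_x^\mu)+G_x(\pi_x^\nu)\big]d\rho\ge rm-2\kappa_\theta(\rho)r^{1+\theta}.\qquad∎$$

**Lemma 8 (four-point inequality).** For $\rho'\in\mathcal P(B)$ put
$$D(\rho,\rho')=[f_\rho(\nu)-f_\rho(\mu)]-[f_{\rho'}(\nu)-f_{\rho'}(\mu)].$$
Then $D(\rho,\rho')\le2W_1(\rho,\rho')$. Moreover, for all $a>0$ and $p\in[1,\infty)$,
$$D(\rho,\rho')\le a\,m+\kappa_\theta(\rho)\,a^{1+\theta}+2a^{1-p}\,W_p^p(\rho,\rho').$$

*Proof.* The second moments and the terms $\tau H$ cancel, so
$$D(\rho,\rho')=[\Gamma(\rho',\nu)-\Gamma(\rho,\nu)]-[\Gamma(\rho',\mu)-\Gamma(\rho,\mu)].$$
The first claim follows from the Lipschitz property of $\Gamma$.

Let $(X,X')$ be a $W_p$-optimal coupling of $\rho$ and $\rho'$, and put $V=X'-X$. If $\phi$ is optimal for $(\rho,\nu)$, then (2) gives
$$\Gamma(\rho',\nu)-\Gamma(\rho,\nu)\le\mathbb E[\phi(X+V)-\phi(X)].$$
Given $(X,X')$, draw $Y$ with law $\pi^\mu_X$; this is the "shadow" coupling of [EN]. By data processing, the mutual information of $(X',Y)$ is at most that of $(X,Y)$. Using $(X',Y)$ as a competitor, we get
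$$\Gamma(\rho',\mu)-\Gamma(\rho,\mu)\ge\mathbb E[V\cdot Y]=\mathbb E[V\cdot T^\mu(X)].$$
Hence $D(\rho,\rho')\le\mathbb E\,g_X(V)$, where
$$g_x(v)=\phi(x+v)-\phi(x)-v\cdot T^\mu(x).$$
Since $T^\nu(x)\in\partial\phi(x)$, inequality (3) gives
$$g_x(v)\le a|T^\nu(x)-T^\mu(x)|+\Delta_a\phi(x)\qquad\text{for }|v|\le a.$$
The function $g_x$ is 2-Lipschitz. So the same bound holds for every $v$ after adding $2(|v|-a)_+$, which is at most $2a^{1-p}|v|^p$. Take expectations and use (6). ∎

## 5. Proof of Theorem 1

Take $\mu=\mu_P$ and $\nu=\mu_Q$. For every $\gamma\in\Pi(P,Q)$, minimality gives
$$\int[J(\rho)-D(\rho,\rho')]\,d\gamma=2[F_P(\mu)-F_P(\bar\mu)]+[F_Q(\nu)-F_Q(\mu)]\le0 .$$
For $\rho\in S$, apply Lemma 7 with $r=4a$, then Lemma 8 and (6). Since $4^{1+\theta}\le16$,
$$J(\rho)-D(\rho,\rho')\ge a\,W_1(\mu,\nu)-17\kappa_\theta(\rho)a^{1+\theta}-2a^{1-p}W_p^p(\rho,\rho').$$
For $\rho\notin S$, use $J(\rho)-D(\rho,\rho')\ge-2W_1(\rho,\rho')$. Neither inequality involves plans or potentials, so no measurable selection is needed. Integrating and dividing by $aP(S)$ gives
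$$W_1(\mu,\nu)\le17Ka^\theta+\frac2{\alpha a^p}\int_{\{\rho\in S\}}W_p^p(\rho,\rho')\,d\gamma+\frac2{\alpha a}\int_{\{\rho\notin S\}}W_1(\rho,\rho')\,d\gamma.\tag{7}$$

Suppose that $p=1$ or $\alpha=1$. Optimizing over $\gamma$ yields
$$W_1(\mu,\nu)\le17Ka^\theta+2a^{-p}\delta,\qquad\delta=\mathcal W_p^p(P,Q)/\alpha .$$
Choose $a=(\delta/K)^{1/(p+\theta)}$, or let $a\to0$ if $\delta=0$. This proves (a), and (b) for finite $p$. For $p=\infty$, use $\mathcal W_p\le\mathcal W_\infty$ and let $p\to\infty$. ∎

Inequality (7) also shows that the exponent in (b) persists for $\alpha<1$ when only the measures in $S$ are perturbed.

## 6. Sampling and Fisher information

### The upper bound in Theorem 3

Let $\mu=\mu_P$, and let $\nu$ satisfy $F_P(\nu)<\infty$. Since $F_P(\bar\mu)\ge F_P(\mu)$, Lemma 7 with $\theta=1$ and $r=W_1(\mu,\nu)/(4K)$ gives
$$F_P(\nu)-F_P(\mu)\ge\int J\,dP\ge\frac\alpha{16K}W_1^2(\mu,\nu).\tag{8}$$
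If $\nu$ minimizes $F_Q$, then also
$$F_P(\nu)-F_P(\mu)\le\int[\Gamma(\rho,\nu)-\Gamma(\rho,\mu)]\,d(Q-P)(\rho).\tag{9}$$
The integrand has absolute value at most $W_1(\mu,\nu)$. Writing $\|P-Q\|$ for the total mass of $|P-Q|$, we obtain
$$W_1(\mu_P,\mu_Q)\le\frac{16K}\alpha\|P-Q\|.\tag{10}$$

We now use the replace-one argument of [BE, SSSS]. Let $\hat\mu_n^{(i)}$ be the estimator computed after replacing $\rho_i$ by an independent copy. Let $N_i$ be the number of indices $j\ne i$ with $\kappa_1(\rho_j)\le K$.

If $N_i\ge1$, apply (10) to the two empirical populations, with $N_i/n$ in place of $\alpha$. This gives
$$W_1(\hat\mu_n,\hat\mu_n^{(i)})\le\frac{32K}{N_i}\le\frac{64K}{N_i+1}.$$
The last bound is trivial if $N_i=0$. The variable $N_i$ is binomial with $n-1$ trials and success probability at least $\alpha$, so $\mathbb E(N_i+1)^{-1}\le1/(\alpha n)$.

Take expectations in (9) with $Q=P_n$. The term containing $\Gamma(\rho,\mu_P)$ has mean zero. Also, $\hat\mu_n^{(i)}$ is independent of $\rho_i$ and has the same law as $\hat\mu_n$. Hence
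$$\mathbb E[F_P(\hat\mu_n)-F_P(\mu_P)]\le\frac1n\sum_i\mathbb E\big[\Gamma(\rho_i,\hat\mu_n)-\Gamma(\rho_i,\hat\mu_n^{(i)})\big]\le\frac{64K}{\alpha n}.$$
Combining this with (8) proves the upper bound. ∎

### Proof of Proposition 4

Write $\mu=\mu_P$ and $\nu=\mu_Q$. We use the following facts from [CEK], recalled in [CGM, Theorem 3.1 and §3.3]. We have $\|\mu\|_\infty\le M\alpha^{-d}$. There are convex 1-Lipschitz Brenier potentials $u_\rho$ from $\mu$ to $\rho$, and $v_{\rho'}$ from $\nu$ to $\rho'$, such that on $B$
$$\tau\log\mu=\int u_\rho\,dP-\tfrac12|\cdot|^2,\qquad\tau\log\nu=\int v_{\rho'}\,dQ-\tfrac12|\cdot|^2 .$$
These identities can be differentiated under the integral sign almost everywhere.

Fix $\rho,\rho'$. We may take $v_{\rho'}$ and its dual potential $w$ to be conjugate to each other over $B$, so that $w$ is 1-Lipschitz. Integrate (5), for the pair $(v_{\rho'},w)$, against the optimal plan from $\mu$ to $\rho$:
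$$r\|\nabla u_\rho-\nabla v_{\rho'}\|_{L^1(\mu)}-\kappa_1(\mu)r^2\le\int v_{\rho'}\,d\mu+\int w\,d\rho-\Gamma(\mu,\rho).$$
The right side equals
$$\int v_{\rho'}\,d(\mu-\nu)+\int w\,d(\rho-\rho')+\Gamma(\nu,\rho')-\Gamma(\mu,\rho).$$
By (2), this is at most $\int(v_{\rho'}-u_\rho)\,d(\mu-\nu)+2W_1(\rho,\rho')$.

Integrate against an optimal coupling of $P$ and $Q$. The first term becomes $\tau\int\log(\nu/\mu)\,d(\mu-\nu)$, which is nonpositive. Optimizing over $r$ gives
$$\tau\|\nabla\log\mu-\nabla\log\nu\|_{L^1(\mu)}\le\big(8\kappa_1(\mu)\,\mathcal W_1(P,Q)\big)^{1/2}.$$
Finally, $\tau|\nabla\log\mu-\nabla\log\nu|\le2$ almost everywhere, and Lemma 5 bounds $\kappa_1(\mu)$. ∎

## 7. Lower bounds

Here $\lambda=\tau=0$ and $d\ge2$. All examples lie in a ball whose radius depends only on $d$, so a fixed dilation places them in $B$.

We use the following description from [AC]. If $\rho_1$ is absolutely continuous and all $w_i>0$, the barycenter of $\sum_iw_i\delta_{\rho_i}$ is the law of $\sum_iw_iX_i$ under a coupling $X_i\sim\rho_i$ that maximizes $\mathbb E|\sum_iw_iX_i|^2$. For two measures, this coupling is given by the Brenier map.

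### Proof of Theorem 2(a)

Let $0<\varepsilon\le1/10$, and let $(U,V,\zeta)$ be uniform on $[-1,1]\times[-1,1]\times[-1,1]^{d-2}$. Then $X=(U,\varepsilon V,\zeta)$ is uniform on a slab $L$ of volume $2^d\varepsilon$. Set
$$A_\pm=\begin{pmatrix}\varepsilon&\pm1\\\pm1&2/\varepsilon\end{pmatrix}\oplus I_{d-2},\qquad Y_\pm=A_\pm X=\big(\varepsilon(U\pm V),\ \pm U+2V,\ \zeta\big).$$
The matrices $A_\pm$ are positive definite with determinant 1, and $|Y_\pm|\le3\sqrt d$.

Let $\beta$ be uniform on $\{7\sqrt d\le|x|\le8\sqrt d\}$, let $t=\varepsilon^\theta$, and put
$$\rho=(1-t)\beta+t\,\mathrm{Law}(X),\quad\sigma_\pm=(1-t)\beta+t\,\mathrm{Law}(Y_\pm),\quad P_\pm=\tfrac12(\delta_\rho+\delta_{\sigma_\pm}).$$
The three densities have $L^s$ norm at most $\|\beta\|_{L^s}+1$. Replacing $U$ by $-U$ in $Y_-$ couples it to $Y_+$ within distance $4\varepsilon$. Thus
$$\mathcal W_p(P_+,P_-)\le4\varepsilon^{1+\theta/p}.$$

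To find the optimal maps, consider the convex functions
$$g_\pm(x)=\max_{x'\in L}\big(A_\pm x'\cdot x-\tfrac12A_\pm x'\cdot x'\big).$$
They equal $\frac12A_\pm x\cdot x\ge0$ on $L$ and are at most $3\sqrt d\,|x|$ everywhere. So the convex function $\max(g_\pm,\frac12|x|^2-d)$ equals $g_\pm$ on $L$ and equals $\frac12|x|^2-d$ on the support of $\beta$. Its gradient is therefore the Brenier map from $\rho$ to $\sigma_\pm$, and
$$\mu_{P_\pm}=(1-t)\beta+t\,\mathrm{Law}(Z_\pm),\qquad Z_\pm=\tfrac12(X+Y_\pm).$$

The sum of the first two coordinates of $Z_-$ is $V+\varepsilon U/2\le1.05$. For $Z_+$ this sum is $U+V+\varepsilon(U/2+V)$. It is at least $3/2$ on the event $\{U,V\ge3/4\}$, which has probability $1/64$. Also $|Z_+|\le2\sqrt d$. So on that event $Z_+$ is at distance at least $1/4$ from the support of $\mu_{P_-}$. Hence
$$W_q^q(\mu_{P_+},\mu_{P_-})\ge4^{-q}\varepsilon^\theta/64.\qquad∎$$

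### Proof of Theorem 2(b)

We move $2N+1$ atoms by $O(N^{-2})$ in such a way that the optimal assignment shifts cyclically. It suffices to treat $d=2$. In higher dimension, multiply the source by the uniform measure on $[0,1]^{d-2}$ and pad the atoms with zeros.

Let $b=1/25$ and $\varepsilon=1/N$. For $-N\le k\le N$ define the affine functions
$$\ell_k^\pm(x)=k\varepsilon x_1-\tfrac12k^2\varepsilon^2x_2\mp b\varepsilon^2\big[k-(-1)^k(x_2-3)\big],$$
and let $\phi_\pm=\max_k\ell_k^\pm$. With $c_j=1+2(-1)^j(x_2-3)$, we have
$$\varepsilon^{-1}(\ell_{j+1}^\pm-\ell_j^\pm)=x_1-(j+\tfrac12)\varepsilon x_2\mp b\varepsilon c_j.\tag{11}$$
Let $I_k=(1,2)$ for even $k$ and $I_k=(4,5)$ for odd $k$. Define
$$E_k=\{x:\ x_2\in I_k,\ |x_1-(k+\tfrac12)\varepsilon x_2|<b\varepsilon\}\quad(-N\le k<N),$$
$$E_N=(-b\varepsilon,b\varepsilon)\times(-2,-1).$$

*On $E_k$ with $k<N$*, we have $|c_j|\le5$ for all $j$, and $c_k\le-1$. Since $6b<1$, expression (11) is positive for $j<k$ and negative for $j>k$. For $j=k$ it is positive for $\ell^+$ and negative for $\ell^-$. So the unique maximizing index is $k$ for $\phi_-$ and $k+1$ for $\phi_+$.

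*On $E_N$*, we have $|c_j|\le11$. Since $12b<1/2$, expression (11) has the sign of $j+\frac12$. So the maximum is attained at $N$ or $-N$. As $\ell_N^\pm-\ell_{-N}^\pm=2(x_1\mp b\varepsilon)$, the maximizing index is $N$ for $\phi_-$ and $-N$ for $\phi_+$.

The sets $E_k$ are therefore disjoint, and each has area $2b\varepsilon$. The uniform probability $\rho$ on their union has density at most $25/4$. The Brenier map $\nabla\phi_\pm$ sends $\rho$ to the uniform measure $\sigma_\pm$ on the $2N+1$ points
$$\big(k\varepsilon,\ -\tfrac12k^2\varepsilon^2\pm(-1)^kb\varepsilon^2\big).$$
Put $P_\pm=\alpha\delta_\rho+(1-\alpha)\delta_{\sigma_\pm}$. Then
$$\mathcal W_\infty(P_+,P_-)\le W_\infty(\sigma_+,\sigma_-)\le2bN^{-2}.$$

The barycenter $\mu_{P_\pm}$ is the image of $\rho$ under $\Phi_\pm=\alpha\,\mathrm{id}+(1-\alpha)\nabla\phi_\pm$. Take $N$ so large that $2b\varepsilon\le1-\alpha$. Then:

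- $\Phi_-(E_N)\subset\{z_1\ge(1-\alpha)/2,\ z_2\le-\alpha\}$;
- $\Phi_+(E_N)\subset\{z_1\le-(1-\alpha)/2\}$;
- $\Phi_+(E_k)\subset\{z_2\ge0\}$ for $k<N$.

So $\Phi_-(E_N)$ is at distance at least $1-\alpha$ from the support of $\mu_{P_+}$, and
$$W_q^q(\mu_{P_+},\mu_{P_-})\ge\frac{(1-\alpha)^q}{2N+1}.\qquad∎$$

*Remark.* The barycenter is a Lipschitz image of the optimal plan. So the two plans above are at $W_2$ distance at least $cN^{-1/2}$, and the same bound holds for the two maps in $L^2(\rho)$. Over the class of uniformly bounded source densities on a fixed ball, the $W_2$ stability exponent for plans and maps is therefore exactly $1/4$. This closes the gap between $1/4$ and $1/3$ noted in [F, §1.2]. The $W_2$ example in [WW] uses a source with unbounded support.

### The lower bound in Theorem 3

Let $X$ be uniform on $[-1,1]^d$, with law $\rho$. Let $u=2e_1+e_2$ and $v=2e_1-e_2$, and let $\sigma_u,\sigma_v$ be uniform on $\{\pm u\}$ and $\{\pm v\}$. For $w\in[\frac1{10},\frac18]$ set
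$$P_w=(1-2w)\delta_\rho+w\delta_{\sigma_u}+w\delta_{\sigma_v}.$$
This population satisfies (H) with $\alpha=3/4$.

Choose signs $\xi,\eta$, as functions of $X$, to maximize the norm of
$$Z=(1-2w)X+w(\xi u+\eta v).$$
The maximizer is almost surely unique and is odd in $X$, so both signs are uniformly distributed. The coupling is thus admissible and pointwise optimal. Hence $\mu_{P_w}=\mathrm{Law}(Z)$.

Put $g(z)=|z_2|-2|z_1|$ and $k=3w/(1-2w)\le\frac12$. The four values of $\xi u+\eta v$ are $\pm4e_1$ and $\pm2e_2$. Comparing them gives two cases:

- If $g(X)>k$, the best value is $2\,\mathrm{sgn}(X_2)e_2$, and $g(Z)=(1-2w)g(X)+2w\ge5w\ge\frac12$.
- If $g(X)<k$, the best value is $4\,\mathrm{sgn}(X_1)e_1$, and $g(Z)=(1-2w)g(X)-8w\le-5w\le-\frac12$.

The first case has probability $(1-k)^2/4$, whose derivative in $w$ is at most $-3/4$. The sets $\{g\ge\frac12\}$ and $\{g\le-\frac12\}$ are at distance at least $5^{-1/2}$. Hence
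$$W_q^q(\mu_{P_w},\mu_{P_{w'}})\ge\tfrac34\,5^{-q/2}\,|w-w'|.$$

We finish with Le Cam's two-point argument. Take $w=1/10$ and $w'=w+1/(40\sqrt n)$. Then
$$\mathrm{KL}(P_{w'}^{\otimes n}|P_w^{\otimes n})\le n\,\chi^2(P_{w'}|P_w)=25n(w'-w)^2=1/64 .$$
By Pinsker's inequality, the two laws of the sample have common mass at least $1/2$. By the triangle inequality, every estimator $\tilde\mu$ satisfies
$$\max_{P\in\{P_w,P_{w'}\}}\mathbb E_P\,W_q(\tilde\mu,\mu_P)\ge\tfrac14W_q(\mu_{P_w},\mu_{P_{w'}})\ge c\,n^{-1/(2q)}.\qquad∎$$
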